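\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\ord}{ord}

\title[Normal bundles and the formal principle]{The normal bundles for which Hirschowitz's conjecture on the formal principle holds}
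\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hirschowitz conjectured that an unobstructed compact submanifold $A$ with globally generated normal bundle $N$ satisfies the formal principle. Hwang proved this for sufficiently general deformations of $A$, when the sections of $N$ separate points. We determine, for every compact complex manifold $A$, the bundles $N$ for which the conjecture holds as stated: either $H^0(A,N^*)=0$, or the natural map $H^1(A,S^2N^*)\to H^1(A,\sO_A)\otimes S^2H^0(A,N)^*$ is injective. For instance, in codimension two the conjecture fails precisely for $N=\sO_A\oplus L$ with $|L|$ mapping $A$ onto a rational normal curve. For K\"ahler $A$, we also solve the same problem with the unobstructedness assumption removed.
\end{abstract}

\maketitle

\section{Introduction}

The formal neighborhood of a compact complex submanifold records all of its infinitesimal neighborhoods. We are concerned with the question of when it determines an actual neighborhood. Throughout, $A$ is a connected compact complex manifold. For an embedding $A\subset X$ in a complex manifold, we write $(A/X)_\ell$, $(A/X)_\infty$ and $(A/X)_{\sO}$ for the $\ell$-th infinitesimal neighborhood, the formal neighborhood and the germ of $X$ along $A$. Our terminology is that of \cite{Hw}.

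\begin{definition}\label{d.FP}
The embedding $A\subset X$ \emph{satisfies the formal principle} if, for every formal isomorphism $\psi:(A/X)_\infty\to(\tilde A/\tilde X)_\infty$ to another embedding and every $\ell\ge1$, some biholomorphism $(A/X)_{\sO}\to(\tilde A/\tilde X)_{\sO}$ agrees with $\psi$ on $(A/X)_\ell$. It is \emph{unobstructed} if the Douady space of $X$ is smooth at $[A]$.
\end{definition}

Arnold \cite{Ar} showed that the formal principle can fail. Hirschowitz \cite{Hi} expected it to hold for submanifolds that move freely. His conjecture is formulated in \cite{Hw} as follows.

\begin{conjecture}\label{c.Hi}
The formal principle holds for every unobstructed $A\subset X$ whose normal bundle is globally generated.
\end{conjecture}

The conjecture is known when the normal bundle is trivial (Theorem 2.2 of \cite{Ks}, attributed there to Hirschowitz). It is also known when the normal bundle is sufficiently positive, by the convergence theorems of Commichau--Grauert \cite{CG} and Hirschowitz \cite{Hi}. For the bundles in between, Hwang obtained the following from Cartan's equivalence method.

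\begin{theorem}[\cite{Hw}]\label{t.Hw}
Let $\sK$ be a connected open subset of the smooth locus of the Douady space of $X$. Assume that each member $A$ of $\sK$ is a connected submanifold with globally generated normal bundle, and that the subspaces $H^0(A,N_{A/X}\otimes{\bf m}_x)$, $x\in A$, are pairwise distinct. Then the members outside a nowhere-dense subset $\sS\subset\sK$ satisfy the formal principle.
\end{theorem}

Hong and Hwang \cite{HH} later proved the convergence of formal isomorphisms for general members of bracket-generating families satisfying two nondegeneracy conditions. Both results exclude a set of members which is produced by a prolongation procedure. They leave open whether that set is really needed, and whether a given submanifold lies outside it.

Our main result decides Conjecture \ref{c.Hi} for each normal bundle. If $N$ is globally generated, then $N^*$ is a subbundle of $\sO_A\otimes H^0(A,N)^*$. Its symmetric powers give maps
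$$\kappa_m:H^1(A,S^mN^*)\longrightarrow H^1(A,\sO_A)\otimes S^mH^0(A,N)^*.$$

\begin{theorem}\label{t.main}
For a globally generated vector bundle $N$ on a connected compact complex manifold $A$, the following are equivalent.
\begin{itemize}
\item[(1)] Every unobstructed embedding of $A$ with normal bundle $N$ satisfies the formal principle.
\item[(2)] Any two unobstructed embeddings of $A$ with normal bundle $N$ that are formally isomorphic have biholomorphic germs.
\item[(3)] Either $H^0(A,N^*)=0$, or $\kappa_2$ is injective.
\end{itemize}
\end{theorem}

Thus every member whose normal bundle satisfies (3) can be removed from the set $\sS$ in Theorem \ref{t.Hw}, and the separation of points is not needed for such members. No weaker condition on the normal bundle guarantees the formal principle. The new content concerns the nontrivial bundles with $H^0(A,N^*)\ne0$, which lie between the two classical cases. Condition (3) is often easy to check, as the next two theorems show.

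\begin{theorem}\label{t.split}
Let $N$ be a globally generated bundle on $A$ which has rank two or is a direct sum of line bundles. Then Conjecture \ref{c.Hi} fails for $N$ if and only if $N$ has a direct summand $\sO_A\oplus L$, where $L$ is a line bundle whose complete linear system maps $A$ onto a rational normal curve of degree $\ge1$.
\end{theorem}

In particular, in codimension two, Theorem \ref{t.Hw} holds with $\sS=\emptyset$ unless the members of $\sK$ are rational curves.

\begin{theorem}\label{t.ample}
Conjecture \ref{c.Hi} holds when the normal bundle is $E\oplus\sO_A^{\oplus k}$, where $k\ge 0$ and $E$ is ample and globally generated of rank less than $\dim A$. It fails for the bundle $T\BP^n\oplus\sO$ on $\BP^n$, for each $n\ge1$.
\end{theorem}

For the last bundle, $x\mapsto H^0(A,N\otimes{\bf m}_x)$ is an embedding into a Grassmannian, and this persists under small deformations of an unobstructed submanifold. So Theorem \ref{t.Hw} is false without $\sS$, in every positive dimension of $A$.

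Our method does not use the deformations of $A$ in its analytic part, so it also applies to obstructed embeddings.

\begin{theorem}\label{t.all}
Let $N$ be a globally generated bundle on $A$. If $H^0(A,N^*)=0$ or $H^1(A,S^2N^*)=0$, then every embedding of $A$ with normal bundle $N$, obstructed or not, satisfies the formal principle. If $A$ is K\"ahler and both groups are nonzero, then there are two formally isomorphic embeddings with normal bundle $N$ whose germs are not biholomorphic.
\end{theorem}

When $N$ violates (3), we do not classify the individual embeddings that fail the formal principle. For such bundles our results complement Theorem \ref{t.Hw} and do not imply it.

Here is the idea of the proof. Write $N=E\oplus\sO_A^{\oplus k}$ with $H^0(A,E^*)=0$. If $k\geq 1$ and $\kappa_2$ is injective, then all $\kappa_m$ are injective, and $(A/X)_\infty$ fibers formally over $\C^k$. A Hartogs-type property of $E$ confines the restrictions of a formal map to the fibers within a finite-dimensional analytic family, to which Artin's approximation theorem applies. If $\kappa_2$ is not injective, its kernel yields a central extension of the vector group $H^0(A,E)$. We use this extension to build Euler's equation $t^2\sigma'=\sigma-t$ into a neighborhood of $A$.

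Several ingredients have precedents. The use of concavity to prove convergence goes back to \cite{CG}, the reduction to finite dimension by compactness to Douady \cite{Do}, and the study of obstructions to extending defining functions to Ueda \cite{Ue}. In CR geometry, convergence along leaves was combined with approximation across them in \cite{BRZ}, and divergent equivalences were obtained from singular differential equations in \cite{KS}.

Section 2 contains the approximation theorem. Theorems \ref{t.main}--\ref{t.all} are proved in Section 3.

\section{Approximation of formal maps}

\subsection{}\label{ss.not}
We fix notation for the rest of the paper. Let $N$ be globally generated and put $k=\dim H^0(A,N^*)$. Every nonzero section of $N^*$ pairs to a nonzero constant with some section of $N$. Hence
$$N=E\oplus\sO_A^{\oplus k},\qquad H^0(A,E^*)=0,$$
where $E$ is the common kernel of the sections of $N^*$. Put $V=H^0(A,E)$ and define $M$ by
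\begin{equation}\label{e.M}
0\to M\to V\otimes\sO_A\to E\to0.
\end{equation}
A linear form on $V$ that kills $M_x$ for all $x$ in a nonempty open set $U\subset A$ kills all $M_x$, so it is a section of $E^*$. Therefore
\begin{equation}\label{e.span}
\text{the subspaces $M_x$, $x\in U$, span $V$.}
\end{equation}

The aim of this section is the following result.

\begin{theorem}\label{t.approx}
Let $A\subset X$ have globally generated normal bundle $N$. Assume that each section of $N^*$ is the differential of a formal function on $(A/X)_\infty$ vanishing on $A$. Then for every complex manifold $Z$, every formal map $\psi:(A/X)_\infty\to Z$ and every $\ell\ge1$, there is a holomorphic map $\Psi:(A/X)_{\sO}\to Z$ that agrees with $\psi$ on $(A/X)_\ell$. In particular, $A\subset X$ satisfies the formal principle.
\end{theorem}

The last assertion follows from the first. Indeed, if $\psi$ is a formal isomorphism, then $\Psi$ is injective on $A$ and has invertible differential along $A$, so it is a biholomorphism of germs.

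Fix a Hermitian norm on $V$ and give $E$ the quotient metric. For $U\subset A$ and $a>0$, write $T_a(U)=\{p\in E|_U:|p|<a\}$.

\begin{lemma}\label{l.Hartogs}
Let $U'\Subset U$ be open subsets of $A$, with $U$ connected. There are constants $a>1$ and $C$ such that every bounded holomorphic function $g$ on $T_1(U)$ extends to $T_a(U')$ and is bounded there by $C\sup_{T_1(U)}|g|$.
\end{lemma}

\begin{proof}
We may assume $E\neq0$ and $|g|\le1$. Expand $g=\sum g_m$ into homogeneous polynomials along the fibers, so that $|g_m(p)|\le|p|^m$.

Let $v_0\in V$ be a unit vector. By (\ref{e.span}), it is not orthogonal to $M_{x_0}$ for some $x_0\in U$, which means $|v_0(x_0)|<1$. So $|v(x)|\le\delta<1$ for all $x$ in a small ball $B\subset U$ and all unit vectors $v$ near $v_0$. The holomorphic function $x\mapsto g_m(v(x))$ is bounded by $1$ on $U$ and by $\delta^m$ on $B$. By the three circles theorem along chains of balls, it is bounded by $\delta^{\gamma m}$ on $U'$, where $\gamma>0$ depends only on $B,U',U$.

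The unit sphere of $V$ is compact, and every unit vector of $E_x$ is $v(x)$ for a unit vector $v$. Hence $|g_m(p)|\le(\delta'|p|)^m$ on $E|_{U'}$, with $\delta'<1$ independent of $g$ and $m$. Any $a$ with $1<a<1/\delta'$ will do.
\end{proof}

\subsection{}
We begin the proof of Theorem \ref{t.approx} by choosing charts. Let $\hat f=(\hat f_1,\dots,\hat f_k)$ be formal functions vanishing on $A$ whose differentials form a basis of $H^0(A,N^*)$. Embed $A$ in $W=X\times Z$ as the graph of $\psi|_A$. The differential of $({\rm id},\psi)$ makes $E$ a subbundle of $N_{A/W}$, of corank $r$, say. The graph $\hat\Gamma$ of $(\psi,\hat f)$ is a formal submanifold of $W\times\C^k$ along $A\times\{0\}$. We denote the coordinates of $\C^k$ by $\tau$.

Choose finitely many nested coordinate balls $U_i^1\Subset U_i^2\Subset\dots\Subset U_i^5$ in $A$, such that the $U_i^1$ cover $A$. If they are small, we can identify the germ of $W$ along $U_i^5$ with the germ of $E|_{U_i^5}\times\C^r$ along the zero section, by a map inducing the identity on $U_i^5$ and on the subbundle $E$ of the normal bundle. Points of this chart are written $(p,w)$ with $p=(x,y)$, where $x\in U_i^5$, $y\in E_x$ and $w\in\C^r$.

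In the $i$-th chart, $\hat\Gamma$ is given by $w=\hat h_i(p,\tau)$. Here $\hat h_i$ is a formal series in $(y,\tau)$ with coefficients holomorphic on $U_i^5$, and $\hat h_i(p,0)$ vanishes to second order at $y=0$. In a trivialization of $E$, the transition map $(\alpha_{ji},\omega_{ji})$ from chart $i$ to chart $j$ has the form
\begin{equation}\label{e.trans}
\begin{aligned}
\alpha_{ji}(p,w)&=\big(x+O(1),\ y+b_{ji}(x)w+O(2)\big),\\
\omega_{ji}(p,w)&=G_{ji}(x)w+O(2),
\end{aligned}
\end{equation}
where $G_{ji}$ is invertible and $O(d)$ denotes terms of order $\geq d$ in $(y,w)$.

Now rescale every chart by substituting $(\epsilon^2y,\epsilon^3w)$ for $(y,w)$, and keep the same notation. As $\epsilon\to0$,
\begin{equation}\label{e.lim}
(\alpha_{ji},\omega_{ji})(p,w)\longrightarrow(p,G_{ji}(x)w)
\end{equation}
uniformly on compact subsets of $E|_{U_i^5\cap U_j^5}\times\C^r$. The term of degree $m\ge2$ of $\hat h_i(p,0)$ is multiplied by $\epsilon^{2m-3}$.

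\subsection{}
Next we construct a finite-dimensional family of local graphs. Let $\sB$ be the Banach space of tuples $h=(h_i)$ of bounded holomorphic maps $h_i:T_1(U_i^3)\to\C^r$, with the supremum norm. By Lemma \ref{l.Hartogs}, there is $a>1$ such that each $h_j$ extends to $T_{a^2}(U_j^2)$, with a bound proportional to $\|h\|$. Put
$$\Omega_{ij}=T_a(U_i^4\cap U_j^1)\Subset T_{a^2}(U_j^2),$$
and choose $C$ with $|G_{ji}^{-1}h_j|\le C\|h\|$ on $\Omega_{ij}$. The graph of $h_j$, read in chart $i$, has the equation
\begin{equation}\label{e.graph}
\omega_{ji}(p,w)=h_j(\alpha_{ji}(p,w)).
\end{equation}
For $\|h\|<2$, $p\in\Omega_{ij}$ and $|w|<2C+2$, this can be written
$$w=G_{ji}^{-1}h_j(p)+o(1).$$
The error is holomorphic in $(p,w,h)$, and tends to zero uniformly as $\epsilon\to0$ by (\ref{e.lim}) and Cauchy's estimates. For small $\epsilon$, the right side is therefore a contraction of the ball $|w|\le2C+1$. Let $w=R_{ij}(h)(p)$ be its fixed point. Being bounded and holomorphic in $(p,h)$, it depends holomorphically on $h$ in the supremum norm.

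Take a smooth partition of unity $(\chi_j)$ on $A$ subordinate to $(U_j^1)$, and set
$$R(h)_i=\sum_j\chi_jR_{ij}(h),\qquad R_0(h)_i=\sum_j\chi_jG_{ji}^{-1}h_j .$$
These maps $T_a(U_i^4)\to\C^r$ are holomorphic along the fibers. We regard $R(h)$ and $R_0(h)$ as elements of $\prod_iL^2(T_a(U_i^4),\C^r)$, using Lebesgue measure in holomorphic trivializations of $E$. For $\|h\|<2$, their $L^2$-norms are at most a constant $C'$ independent of $\epsilon$.

Let $\sH$ be the subspace of holomorphic elements of this Hilbert space. The rotations $y\mapsto e^{\sqrt{-1}\vartheta}y$ act unitarily, so $\sH$ has an orthonormal basis of elements homogeneous in $y$. The restriction map $\sH\to\sB$ is injective, and it is compact by Montel's theorem. We omit it from the notation. By compactness, there is an orthogonal decomposition $\sH=\sH_0\oplus\sH_1$ such that $\sH_0$ is spanned by finitely many basis elements and $\sH_1\to\sB$ has norm at most $1/(2C')$. The orthogonal projections $\Pi_0,\Pi_1$ of the $L^2$-space onto $\sH_0,\sH_1$ are independent of $\epsilon$. They commute with rotations, so they act term by term on Taylor series in $y$, preserving degrees.

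Define $S=\Pi_1R$ and $S_0=\Pi_1R_0$, with values in $\sB$. Both are bounded by $1/2$ on $\|h\|<2$. Hence the linear operator $S_0$ has norm less than $1$, and Cauchy's estimate gives $\|{\rm d}S\|\le1/2$ on $\|h\|\le1$. So for $c\in\sH_0$ with $\|c\|_{\sB}<1/2$, the equation
\begin{equation}\label{e.fix}
h-S(h)=c
\end{equation}
has a unique solution $h=H(c)$ with $\|h\|\le1$. It is obtained by iteration and is holomorphic in $c$.

Put $\hat c(\tau)=\Pi_0\hat h$, applying $\Pi_0$ term by term. Only finitely many degrees in $y$ contribute, so $\hat c\in\sH_0[[\tau]]$, and $\hat c(0)\to0$ as $\epsilon\to0$. We now fix $\epsilon$ so small that $\|\hat c(0)\|_{\sB}<1/2$.

\begin{lemma}\label{l.order}
Give $y$ weight $1$ and $\tau$ weight $2$, and let $\ord$ denote the weighted order of a series. If $c:(\C^k,0)\to\sH_0$ is a holomorphic germ with $c\equiv\hat c \bmod(\tau)^d$ for some $d\ge1$, then
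$$\ord\big(H(c(\tau))-\hat h\big)\ge2d,\qquad \ord\big(R_{ij}(H(c(\tau)))-\hat h_i\big)\ge2d.$$
\end{lemma}

\begin{proof}
Let $\sM$ be the space of formal series $g=\sum g_{m,\nu}\tau^\nu$ with $\ord g\ge2$, where $g_{m,\nu}\in\sB$ is homogeneous of degree $m$ in $y$. For $g\in\sM$, equation (\ref{e.graph}) with $g$ in place of $h$ has a unique formal solution $w=R_{ij}(g)$ of order $\ge2$. Indeed, by (\ref{e.trans}), the part of weight $n$ of the equation reads
$$w^{(n)}=G_{ji}^{-1}g_j^{(n)}+(\text{terms determined by parts of $w$ and $g$ of weight}<n).$$
The coefficients of the solution are holomorphic over $U_i^5\cap U_j^3$, so each term is bounded on $\Omega_{ij}$. Applying the partition of unity and $\Pi_1$ term by term, we obtain a map $S:\sM\to\sM$, for which $S(g)^{(n)}-S_0(g^{(n)})$ depends only on the parts of $g$ of weight $<n$. Since ${\rm id}-S_0$ is injective,
\begin{equation}\label{e.ord}
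\ord(g-g')=\ord\big((g-S(g))-(g'-S(g'))\big)\quad\text{for }g,g'\in\sM.
\end{equation}

The $\hat h_i$ describe a single formal submanifold, so $R_{ij}(\hat h)=\hat h_i$. Each term of $\hat h$ lies in $\sH$. Thus $S(\hat h)=\Pi_1\hat h$, that is, $\hat h-S(\hat h)=\hat c$.

If $h\in\sB$ with $\|h\|\le 1$ vanishes to second order at $y=0$, then so does $R_{ij}(h)$, by (\ref{e.trans}) and (\ref{e.graph}), and hence so does $S(h)$. By iteration, $H(\hat c(0))$ vanishes to second order at $y=0$. So the Taylor series $g$ of $H(c(\tau))$ lies in $\sM$. By uniqueness, $R_{ij}(g)$ is the Taylor series of $R_{ij}(H(c(\tau)))$, and (\ref{e.fix}) gives $g-S(g)=c$. Now (\ref{e.ord}) yields the first inequality, and the recursion for $w^{(n)}$ yields the second.
\end{proof}

\subsection{}
We use Artin's theorem (Theorem 1.2 of \cite{At}): a formal solution without constant term of a finite system of convergent equations agrees, up to any prescribed order, with a convergent solution.

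\begin{proof}[Proof of Theorem \ref{t.approx}]
For $p\in T_1(U_i^1\cap U_j^1)$, consider the holomorphic maps
$$F_{ijp}(c)=H(c)_i(p)-R_{ij}(H(c))(p)$$
on the ball $\|c\|_{\sB}<1/2$ of the finite-dimensional space $\sH_0$. We claim that $F_{ijp}(\hat c(\tau))=0$. The coefficient of $\tau^\nu$ in this series is holomorphic in $p$, and it does not change if $\hat c$ is truncated modulo $(\tau)^d$ with $d>|\nu|$. By Lemma \ref{l.order}, it vanishes to order at least $2d-2|\nu|$ at $y=0$. As $d$ is arbitrary, the claim follows.

The germs at $\hat c(0)$ of the components of all $F_{ijp}$ generate a finitely generated ideal. Artin's theorem, applied to $\hat c-\hat c(0)$, gives a convergent $c(\tau)\equiv\hat c(\tau)\bmod(\tau)^{\ell+1}$ with $F_{ijp}(c(\tau))=0$ for all $i,j,p$. By the identity theorem, these equations hold on a common neighborhood of $\tau=0$.

Therefore the graphs $w=H(c(\tau))_i(p)$ patch together to a germ of submanifold $\Gamma\subset X\times Z\times\C^k$ along $A\times\{0\}$. By Lemma \ref{l.order}, it agrees with $\hat\Gamma$ up to order $\ell$. Since $\ell\ge1$, the projection $\Gamma\to X$ is a biholomorphism of germs along $A$. Its inverse, followed by the projection to $Z$, is the required map $\Psi$.
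\end{proof}

\section{Proofs of Theorems \ref{t.main} -- \ref{t.all}}

We keep the notation of Subsection \ref{ss.not}. The first lemma reduces infinitely many cohomological conditions to one. Condition (B) below is analogous to the integrability criterion of Hwang and Mok \cite{HM} for the distribution spanned by minimal rational tangents.

\begin{lemma}\label{l.kappa}
Assume $k\ge1$. The following are equivalent.
\begin{itemize}
\item[(i)] $\kappa_2$ is injective.
\item[(ii)] Both of the following hold:
\begin{itemize}
\item[(A)] every section of $M^*$ is the restriction of an element of $V^*$;
\item[(B)] no nonzero $\beta\in\wedge^2V^*$ vanishes on $M_x\times M_x$ for all $x\in A$.
\end{itemize}
\item[(iii)] $\kappa_m$ is injective for all $m$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K_m$ be the kernel of $H^1(A,S^mE^*)\to H^1(A,\sO_A)\otimes S^mV^*$. Then ${\rm Ker}(\kappa_m)=\bigoplus_{j=1}^mK_j\otimes S^{m-j}\C^k$. By the dual of (\ref{e.M}), condition (A) is equivalent to $K_1=0$.

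Local sections of $S^mE^*$ are holomorphic families, parametrized by $x$, of forms of degree $m$ on $V$ killed by the derivatives $\p_w$ for $w\in M_x$. A class in $K_m$ is represented by a cocycle $(p_i-p_j)$ in $S^mE^*$, where the $p_i$ are local sections of $S^mV^*\otimes\sO_A$. It vanishes if and only if there is $p\in S^mV^*$ such that all $p_i-p$ are sections of $S^mE^*$.

Assume (i), that is, $K_1=K_2=0$. Let $\beta\in\wedge^2V^*$ vanish on every $M_x\times M_x$. Using local splittings $v=v_E+v_M$ of (\ref{e.M}), put $p_i(v)=\beta(v_E,v_M)$. Then $\p_wp_i(v)=\beta(v,w)$ for $w\in M_x$, so $(p_i-p_j)$ defines a class in $K_2=0$. Hence some $p\in S^2V^*$ satisfies $\p_wp(v)=\beta(v,w)$ for all $x$ and $w\in M_x$, and so for all $w\in V$ by (\ref{e.span}). The left side is symmetric in $(v,w)$, which forces $\beta=0$. This proves (ii).

Assume (ii), and let $(p_i-p_j)$ represent a class in $K_m$. The functions $\p_wp_i(v)$, $w\in M_x$, patch to a section of $S^{m-1}V^*\otimes M^*$. By (A), this section is the restriction of a $1$-form $\omega$ on $V$ with homogeneous coefficients of degree $m-1$. The form $\omega$ is exact on each affine subspace $v+M_x$. So $({\rm d}\omega)_v$ vanishes on every $M_x\times M_x$, and ${\rm d}\omega=0$ by (B). Write $\omega={\rm d}p$ with $p\in S^mV^*$. Then the $p_i-p$ are sections of $S^mE^*$. This proves (iii), which trivially implies (i).
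\end{proof}

\begin{lemma}\label{l.lift}
Let $A\subset X$ have normal bundle $N$. The hypothesis of Theorem \ref{t.approx} holds in each of the following cases:
\begin{itemize}
\item[(a)] $H^1(A,S^mN^*)=0$ for all $m$;
\item[(b)] $A\subset X$ is unobstructed and all $\kappa_m$ are injective.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sI$ be the ideal of $A$. As $N^*=\sI/\sI^2$, it suffices to lift each $f\in H^0(\sO_X/\sI^m)$ to $H^0(\sO_X/\sI^{m+1})$. The obstruction $o(f)$ lies in $H^1(A,S^mN^*)$, which settles (a).

In case (b), let $\sK\stackrel{\rho}{\leftarrow}\sU\stackrel{\mu}{\to}X$ be the universal family over a smooth neighborhood of $[A]$ in the Douady space, and let $\sJ$ be the ideal of $\rho^{-1}([A])\cong A$. Then $\sJ^m/\sJ^{m+1}=\sO_A\otimes S^mH^0(A,N)^*$, and $\mu^*$ induces the natural inclusion of $S^mN^*$ in this bundle. Induction on $m$ shows that every section of $\sO_{\sU}/\sJ^m$ is the pull-back of a function germ on $\sK$. In particular $\mu^*f$ lifts. Its obstruction is $\kappa_m(o(f))$, so $o(f)=0$.
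\end{proof}

We turn to the construction of counterexamples. Suppose that (A) or (B) fails. Then $V\ne0$, and we can choose $\theta\in H^0(A,M^*)$, $\beta\in\wedge^2V^*$ and a weight $e$ of one of two types:
\begin{itemize}
\item[(I)] $\theta$ is not the restriction of an element of $V^*$, $\beta=0$ and $e=1$;
\item[(II)] $\theta=0$, $\beta\ne0$ vanishes on every $M_x\times M_x$, and $e=2$.
\end{itemize}
Let $\pi:P\to A$ be the quotient of $A\times V\times\C$ by the fiberwise action of $M$ given by
$$(x,v,z)\longmapsto\big(x,\ v+w,\ z+\theta_x(w)+\beta(v,w)\big),\qquad w\in M_x.$$
A splitting of (\ref{e.M}) over $U$ identifies $\pi^{-1}(U)$ with $E|_U\times\C$, with coordinates $(x,y,z)$. Thus $P$ is a principal $\C$-bundle over the total space of $E$. We embed $A$ in $P$ by $v=0$, $z=0$.

Fix $0\ne s\in V$. The translations of $z$, the dilations $(v,z)\mapsto(\lambda v,\lambda^ez)$, and the maps
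\begin{equation}\label{e.flow}
(v,z)\longmapsto(v+\sigma s,\ z+\sigma\beta(s,v)),\qquad\sigma\in\C,
\end{equation}
all permute the orbits of $M$. Their generators
$$\p_z,\qquad D=\textstyle\sum_iv_i\p_{v_i}+ez\p_z,\qquad\eta=\p_s+\beta(s,v)\p_z$$
therefore descend to vector fields on $P$.

\begin{lemma}\label{l.finite}
Every formal function on $(A/P)_\infty$ is constant. The space $\fp$ of formal vector fields on $(A/P)_\infty$ is finite-dimensional and consists of holomorphic vector fields.
\end{lemma}

\begin{proof}
We first show that, for any vector bundle $F$ on $A$, the formal sections of $\pi^*F$ form a finite-dimensional space. Put $L_w=\p_w+\beta(v,w)\p_z$ for $w\in V$, so that $[L_w,L_{w'}]=2\beta(w,w')\p_z$. Let $\sD$ be the enveloping algebra of the Lie algebra spanned by the $L_w$ and $\p_z$. Let $\sN$ be the quotient of $\sD\otimes H^0(A,F)^*$ by the left submodule generated by the elements
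\begin{equation}\label{e.rel}
(L_w+\theta_x(w)\p_z)\otimes\gamma,\qquad x\in A,\ w\in M_x,\ \gamma\in F_x^*,
\end{equation}
where $\gamma$ acts on $H^0(A,F)$ through evaluation at $x$.

A formal section of $\pi^*F$ pulls back to an $M$-invariant series $g\in H^0(A,F)[[v,z]]$. It is determined by the linear form $Q\otimes\gamma\mapsto(Q\gamma(g))(0)$, which factors through $\sN$ by invariance. So it is enough to prove $\dim\sN<\infty$.

Filter $\sN$ by the order of operators. The associated graded module is finitely generated over the polynomial ring $S(V\oplus\C\p_z)$ and satisfies the relations (\ref{e.rel}). If $(\lambda,b)\in V^*\oplus\C$ lies in its support, there is a nonzero $u\in H^0(A,F)$ such that
$$(\lambda(w)+b\theta_x(w))\,u(x)=0\quad\text{for all }x\in A,\ w\in M_x.$$
As $u$ is nonzero on a dense set, $\lambda|_M+b\theta=0$. In type (I), this and (\ref{e.span}) force $(\lambda,b)=0$, so $\dim\sN<\infty$ by the Nullstellensatz. In type (II), they force $\lambda=0$. Then the graded module, and hence $\sN$, is finitely generated over the central subring $\C[\p_z]$. On the finite-dimensional $\C(\p_z)$-vector space $\sN\otimes_{\C[\p_z]}\C(\p_z)$, the nonzero scalar $\p_z$ is a commutator. Taking traces shows that this space is zero. So $\sN$ is a finitely generated torsion $\C[\p_z]$-module, and again $\dim\sN<\infty$.

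Taking $F=\sO_A$, we see that the formal functions form a finite-dimensional integral domain, which must be $\C$. The bundle $TP$ has a filtration with quotients $\sO_P$, $\pi^*E$ and $\pi^*TA$, so $\dim\fp<\infty$. Each element of $\fp$ is a formal sum of weight components under the dilations. These components belong to $\fp$ and are polynomial in $(y,z)$. Only finitely many weights can occur, so the sum is finite.
\end{proof}

\begin{proposition}\label{p.counter}
If $k\ge1$ and $\kappa_2$ is not injective, there are two formally isomorphic unobstructed embeddings of $A$ with normal bundle $N$ whose germs are not biholomorphic.
\end{proposition}

\begin{proof}
By Lemma \ref{l.kappa}, the above construction applies. Assume first that $k=1$. On $P\times\C$, with coordinate $t$ on $\C$, consider the vector fields
$$\zeta_0=t^2\p_t+\p_z+D,\qquad\zeta_1=\zeta_0-t\eta.$$
Along $A=A\times\{0\}$, both equal $\p_z$, which is nowhere tangent to $A$. For $c=0,1$, the local orbit spaces of $\zeta_c$ patch to a germ of manifold $X_c\supset A$, with a submersion $q_c:(A/P\times\C)_{\sO}\to(A/X_c)_{\sO}$. Explicitly, $X_c$ is glued from the local transversals $\{z=0\}$ by the holonomy maps, which fix $A$ pointwise. The holomorphic or formal functions on $X_c$ are those on $P\times\C$ killed by $\zeta_c$.

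The normal bundle of $A$ in $X_c$ is $N_{A/P\times\C}/\sO_A\p_z=E\oplus\sO_A$. For small $(v,t)\in V\times\C$, the maps $x\mapsto q_c([x,v,0],t)$ form a family of embeddings whose Kodaira--Spencer map is the identity of $V\oplus\C=H^0(A,N)$. So the dimension of the Douady space at $[A]$ equals that of its Zariski tangent space, and $A\subset X_c$ is unobstructed.

The divergent series $\sigma(t)=\sum_{n\ge0}n!\,t^{n+1}$ satisfies $t^2\sigma'=\sigma-t$. Substituting it in (\ref{e.flow}) gives an automorphism $\Theta$ of $(A/P\times\C)_\infty$ preserving $t$, with
$$\Theta_*\p_z=\p_z,\qquad\Theta_*D=D-\sigma\eta,\qquad\Theta_*(t^2\p_t)=t^2\p_t+t^2\sigma'\eta.$$
Hence $\Theta_*\zeta_0=\zeta_1$, and $\Theta$ induces an isomorphism $(A/X_0)_\infty\to(A/X_1)_\infty$.

Since $t^2\p_t$ commutes with $\zeta_0$, the field $t^2\p_t+t^2\sigma'\eta$ commutes with $\zeta_1$. It descends to a formal vector field on $(A/X_1)_\infty$. This field diverges, because $\sigma'$ diverges while ${\rm d}q_1(\eta)$ is holomorphic with normal component $s\ne0$ along $A$. To distinguish the two germs, we show that every formal vector field $\xi$ on $(A/X_0)_\infty$ converges.

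Local lifts $\tilde\xi$ of $\xi$ to $P\times\C$ are unique up to multiples of $\zeta_0$, and $[\zeta_0,\tilde\xi]$ is a multiple of $\zeta_0$. Thus
$$\xi^\natural=\tilde\xi-t^{-2}\tilde\xi(t)\,\zeta_0$$
is independent of the lift and kills $t$. So $\xi^\natural=\sum_{j\ge-2}t^j\xi_j$ with $\xi_j\in\fp$. The bracket $[\zeta_0,\xi^\natural]$ is a multiple of $\zeta_0$ that kills $t$, so it vanishes. With $T={\rm ad}(\p_z+D)\in{\rm End}(\fp)$, this says
$$j\xi_j+T\xi_{j+1}=0\quad\text{for all }j\in{\mathbb Z},$$
where $\xi_j=0$ for $j<-2$. By Lemma \ref{l.finite}, $\fp$ is the direct sum of two $T$-invariant subspaces on which $T$ is respectively invertible and nilpotent. The components of the $\xi_j$ in the first subspace vanish, by induction on $j$. For $j\ge1$, the relation shows that $\xi_j$ lies in the image of every power of $T$, so its component in the second subspace vanishes too. Thus $t^2\xi^\natural$ is a polynomial in $t$ with coefficients in $\fp$, and is holomorphic by Lemma \ref{l.finite}. Since ${\rm d}q_0(t^2\xi^\natural)=t^2\,(\xi\circ q_0)$, the field $\xi$ converges. This completes the case $k=1$.

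For general $k$, take $X_c\times\C^{k-1}$. By Lemma \ref{l.finite}, a formal function on $(A/P\times\C)_\infty$ is a series in $t$ alone, and it is constant if $\zeta_c$ kills it. So the formal functions on $(A/X_c)_\infty$ are constant. Consequently $X_c\times\{0\}$ is the common zero locus of the holomorphic functions on $(A/X_c\times\C^{k-1})_{\sO}$ that vanish on $A$. A biholomorphism between the two product germs would therefore restrict to one between $(A/X_0)_{\sO}$ and $(A/X_1)_{\sO}$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Clearly (1) implies (2), and (2) implies (3) by Proposition \ref{p.counter}. Assume (3). If $k=0$, the hypothesis of Theorem \ref{t.approx} is vacuous. If $k\ge1$, it holds by Lemmas \ref{l.kappa} and \ref{l.lift}. In both cases we obtain (1).
\end{proof}

For Theorem \ref{t.split}, we need the following fact, which is a form of Green's $K_{p,1}$ theorem (Section 3.c of \cite{Gr}). We include a direct argument.

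\begin{lemma}\label{l.line}
Suppose that $E=L$ is a line bundle and that {\rm (A)} fails. Then $|L|$ maps $A$ onto a rational normal curve.
\end{lemma}

\begin{proof}
Let $\theta\in H^0(A,M^*)$ not come from $V^*$. The elements $s\otimes s'-s'\otimes s$ of $V\otimes H^0(A,L)$ are sections of $M\otimes L$ and generate it. Applying $\theta$ to them gives a skew map $[\ ,\ ]:V\times V\to V$, which determines $\theta$ and satisfies
$$[s,s']s''+[s',s'']s+[s'',s]s'=0\quad\text{in }H^0(A,L^2).$$
Choose points $x_0,\dots,x_n\in A$ and a basis $s_0,\dots,s_n$ of $V$ such that $s_i(x_j)=0$ exactly when $i\ne j$. Since $[s_i,s_j]$ vanishes at $x_l$ for $l\ne i,j$, we can write $[s_i,s_j]=a_{ij}s_j-a_{ji}s_i$ for $i\neq j$. For distinct $i,j,l$, the identity above becomes
$$\frac{a_{ij}-a_{il}}{s_i}+\frac{a_{jl}-a_{ji}}{s_j}+\frac{a_{li}-a_{lj}}{s_l}=0.$$
No two of the $1/s_i$ are proportional, so the three coefficients are all zero or all nonzero.

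If $a_{ij}$ were independent of $j$ for every $i$, then $\theta$ would be the restriction of the linear form $s_i\mapsto a_{ij}$. So we may assume $a_{01}\ne a_{02}$. Then $1/s_2$ lies in the span of $1/s_0$ and $1/s_1$. For $l\ge3$, the number $a_{0l}$ differs from $a_{01}$ or from $a_{02}$, so $1/s_l$ lies in that span as well. Hence the image of $A$ is the curve parametrized by $(1/\lambda_0:\dots:1/\lambda_n)$, where the $\lambda_i$ are pairwise non-proportional binary linear forms. This is a rational normal curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.split}]
Suppose that $N$ has a summand $\sO_A\oplus L$, where $|L|$ maps $A$ onto a rational normal curve of degree $n$. Then $k\ge1$, we may take $L$ to be a summand of $E$, and the corresponding summand $M_L$ of $M$ is the pull-back of $\sO_{\BP^1}(-1)^{\oplus n}$. If $n=1$, a nonzero skew form on $H^0(A,L)\cong\C^2$ violates (B). If $n\ge2$, then $\dim H^0(A,M_L^*)\ge2n>n+1$, which violates (A). The conjecture fails by Lemma \ref{l.kappa} and Theorem \ref{t.main}.

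Suppose that there is no such summand. By Theorem \ref{t.main} we may assume $k\ge1$. Then $E=\bigoplus L_i$ is a sum of nontrivial line bundles, also when $N$ has rank two. Write $V=\bigoplus V_i$ and $M=\bigoplus M_i$ accordingly. None of the $|L_i|$ maps $A$ onto a rational normal curve. So $\dim V_i\ge3$, and (A) holds by Lemma \ref{l.line}.

Let $\beta\in\wedge^2V^*$ vanish on all $M_x\times M_x$, and let $b:V_i\to V_j^*$ be one of its components, possibly with $i=j$. It maps the hyperplane $M_{i,x}$ into the line $L_{j,x}^*\subset V_j^*$, so it has rank at most $2$. If $b\ne0$, then $b(M_{i,x})=L_{j,x}^*$ for $x$ in a nonempty open set, by (\ref{e.span}). These lines span $V_j^*$, contradicting $\dim V_j\ge3$. So (B) holds, and we conclude by Lemma \ref{l.kappa} and Theorem \ref{t.main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ample}]
Ampleness gives $H^0(A,E^*)=0$, so the notation agrees with Subsection \ref{ss.not}. It suffices to check (A) and (B). Let $r<n$ be the rank of $E$ and the dimension of $A$. Le Potier's vanishing theorem (Theorem 7.3.5 of \cite{La}) says that $H^i(A,K_A\otimes E)=0$ for $i\ge r$. By Serre duality, $H^1(A,E^*)=0$, which gives (A).

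Suppose that $\beta$ violates (B) and has rank $2d>0$. Let $\Lambda\subset V^*$ be the annihilator of ${\rm Ker}(\beta)$, so that $\dim\Lambda=2d$. The image of $M_x$ in the symplectic space $V/{\rm Ker}(\beta)$ is isotropic. Hence $\dim(\Lambda\cap E_x^*)\ge d$ for all $x$, and in particular $d\le r$. The variety of pairs consisting of a point $x$ and a line in $\Lambda\cap E_x^*$ has dimension at least $n+d-1$. Its map to $\BP\Lambda\cong\BP^{2d-1}$ is finite, because $E$ is ample. This gives $n\le d\le r$, a contradiction.

For $N=T\BP^n\oplus\sO$, the source of $\kappa_2$ contains $H^1(\BP^n,\Omega^1)\ne0$ and its target is zero. So (3) of Theorem \ref{t.main} fails.
\end{proof}

The last proof uses suspensions of germs tangent to the identity. For neighborhoods of elliptic curves, this construction appears in \cite{LTT}.

\begin{proof}[Proof of Theorem \ref{t.all}]
If $k=0$, Theorem \ref{t.approx} applies directly. Let $k\ge1$ and $H^1(A,S^2N^*)=0$. Then $H^1(A,\sO_A)=0$, since $\sO_A$ is a summand of $S^2N^*$. By Lemma \ref{l.kappa}, all $\kappa_m$ are injective, and their targets vanish. So Lemma \ref{l.lift}(a) and Theorem \ref{t.approx} give the first assertion.

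Now let $A$ be K\"ahler, $k\ge1$ and $H^1(A,S^2N^*)\ne0$. If $H^1(A,\sO_A)=0$, then Proposition \ref{p.counter} applies. Otherwise, by Hodge theory, there is an integral cocycle $(n_{ij})$ on a finite open cover $(U_i)$ whose class in $H^1(A,\sO_A)$ is nonzero.

Let $g_0(t)=t/(1+t)$. By the \'Ecalle--Voronin classification \cite{Vo}, some holomorphic germ $g_1(t)=t-t^2+\cdots$ is formally but not holomorphically conjugate to $g_0$. Thus $\varphi\circ g_1=g_0\circ\varphi$ for a divergent series $\varphi(t)=t+\cdots$. For $c=0,1$, glue the germs $E|_{U_i}\times(\C,0)$ by the identity of $E$ and the iterates $t_i=g_c^{\circ n_{ij}}(t_j)$. We obtain embeddings $A\subset X_c$ with normal bundle $E\oplus\sO_A$, and $\varphi$ defines a formal isomorphism between them. Let $Y_c\subset X_c$ be the submanifold given by the zero section of $E$. It contains $A$ as a hypersurface and retracts onto $A$.

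We claim that formal functions on $(A/Y_c)_\infty$ and on $(A/X_c)_\infty$ are constant. On $Y_c$, a nonzero formal function vanishing on $A$ has local expansions $bt_i^d+b_i(x)t_i^{d+1}+\cdots$ with $d\geq 1$ and a constant $b\ne0$. Comparing them gives $b_i-b_j=d\,b\,n_{ij}$, contrary to the choice of $(n_{ij})$. Next, $H^0(A,S^mE^*)=0$ for $m\ge1$ by (\ref{e.span}). So on $X_c$ the leading term of such a function would be a nonzero multiple of $t^d$, and its restriction to $Y_c$ would be nonzero. This proves the claim.

Suppose that $\Phi:(A/X_1)_{\sO}\to(A/X_0)_{\sO}$ is a biholomorphism. The differentials of the $t_i\circ\Phi$ along $A$ patch to a nonzero section of $E^*\oplus\sO_A$, which must be $b\,{\rm d}t$ for a constant $b\ne0$. Hence the local formal functions
$$u_{ij}=\frac1{t_i\circ\Phi}-\frac1{b\,\varphi(t_j)}$$
on $Y_1$ have no pole along $A$. Since $1/g_0(t)=1/t+1$, they differ from each other by locally constant functions. Subtract from each $u_{ij}$ the pull-back of $u_{ij}|_A$ under the retraction. The results patch to a formal function on $(A/Y_1)_\infty$ vanishing on $A$, which is zero by the claim. So the $u_{ij}$ converge, and therefore $\varphi$ converges, a contradiction.

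This settles the case $k=1$. By the claim, the general case follows by taking products with $\C^{k-1}$, as at the end of the proof of Proposition \ref{p.counter}.
\end{proof}

\end{document}
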